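\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{corA}{Corollary A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fri}{\mathfrak{i}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
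\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\Fitt}{Fitt}

\title{Regular alterations of excellent schemes in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose $R$ is a quasi-excellent ring of characteristic $p>0$ and finite Krull dimension. We prove that every integral separated $R$-scheme of finite type has a regular alteration, and that one can arrange for a given proper closed subset to pull back to a simple normal crossings divisor. Together with resolution of singularities in characteristic zero, this extends de Jong's theorem to every finite dimensional quasi-excellent base ring containing a field. The proof pulls back alterations of algebraic varieties along a family of small perturbations of an embedding, and then removes the parameters of the family using a Bertini theorem for morphisms that contract subvarieties.

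As applications, we obtain proper hypercovers by regular schemes, and we show that the test ideal of any $F$-finite log-$\bQ$-Gorenstein pair on an affine scheme is computed by a regular alteration.
\end{abstract}

\maketitle

\section{Introduction}

Suppose $X$ is an integral Noetherian scheme. An \emph{alteration} of $X$ is a proper, surjective, generically finite map $Y\to X$ with $Y$ integral. In \cite{dJ96}, de Jong showed that every variety has an alteration with $Y$ regular, and this has served ever since as the standard substitute for resolution of singularities. He extended the result to schemes of finite type over an excellent base of dimension at most two \cite{dJ97}. Bases of dimension three are covered by combining his method with the work of Cossart-Piltant, see \cite{CP19,Tem17}. Grothendieck's resolution conjecture predicts that no condition on the base is needed beyond quasi-excellence. In characteristic zero that conjecture is a theorem of Hironaka and Temkin \cite{Hir64,Tem08}.

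De Jong's argument fibers $X$ in curves, and a general excellent scheme has no such fibration. The best general result has been Gabber's weak local uniformization \cite[Expos\'e VII]{ILO14}, which covers any quasi-excellent scheme by finitely many regular schemes. Gabber finds the fibrations on complete local rings and returns to $X$ by approximation, so the regular schemes he obtains are not proper over $X$.

The lack of properness matters in commutative algebra. Ma, McDonald, R.G.\ and Schwede \cite{MMGS} recently proved Huneke's uniform Artin-Rees and uniform Brian\c{c}on-Skoda conjectures \cite{Hun92}. They observe that the key uniform annihilator comes directly from a regular alteration. Since regular alterations were not known to exist for excellent domains, they work instead with truncated hypercovers built from Gabber's theorem.

We show that regular alterations exist in positive characteristic.

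\begin{mainthm}[Theorem \ref{thm.Main}]
Suppose $R$ is a quasi-excellent $\bF_p$-algebra of finite Krull dimension, $X$ is an integral separated $R$-scheme of finite type, and $Z\subsetneq X$ is closed. Then there are an alteration $\pi:Y\to X$ and an open immersion of $Y$ into a regular integral projective $R$-scheme $\overline Y$ such that
\[
\pi^{-1}(Z)\cup(\overline Y\setminus Y)
\]
is a simple normal crossings divisor.
\end{mainthm}

As far as we know, this is new already when $X$ is the spectrum of an $F$-finite local domain of dimension four. Our argument does not cover mixed characteristic, see Remark \ref{rem.Mixed}. Adding the characteristic zero case, we obtain the following.

\begin{corA}[Corollary \ref{cor.Hypercover}]
Suppose $R$ is a quasi-excellent ring of finite dimension containing a field. Then every separated $R$-scheme of finite type has a proper hypercover by regular schemes.
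\end{corA}

In equal characteristic, the Main Theorem also makes the short argument for uniform annihilators in \cite{MMGS} unconditional, see Remark \ref{rem.BS}. In another direction, Blickle-Schwede-Tucker \cite{BST15} described test ideals of $F$-finite schemes using alterations, which for varieties can be taken regular. This last restriction can now be removed.

\begin{corB}[Corollary \ref{cor.TestIdeal}]
Suppose $R$ is an $F$-finite normal domain and $\Delta$ is an effective $\bQ$-divisor with $K_R+\Delta$ $\bQ$-Cartier. Then there is a regular alteration $\pi:Y\to\Spec R$ such that $\tau(R,\Delta)$ is the image of $\Gamma\big(Y,\cO_Y(\lceil K_Y-\pi^*(K_R+\Delta)\rceil)\big)$ under the trace map.
\end{corB}

\subsection{Strategy of the proof and sources of the ideas}

As in Temkin's localization argument \cite{Tem08}, we shrink the image $Z\subseteq\Spec R$ of the singular locus one generic point $\eta$ at a time. In characteristic zero this is done by blowups that leave the regular locus alone. An alteration chosen at $\eta$ will typically create singularities away from $Z$, and the problem is to prevent this.

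A thickening of the fiber of $X$ over $\eta$ is of finite type over a field. We embed it in a toric variety $B$, blow up a suitable ideal, and take a regular alteration $Y$ of the result. We then pull $Y$ back along \emph{all} small perturbations of the embedding at once. The perturbations form a vector bundle $T$ over a blowup of $X$. Away from $Z$ they move the image in every direction, so the pullback is regular there. Over $\eta$ it is regular by a Jacobian computation in the spirit of Elkik's approximation theorem \cite{Elk73}.

This yields an alteration of $T$, which we must cut down to an alteration of $X$. To preserve properness, the equations have to come from a finite cover of $T$, and Bertini's theorem can fail for such linear systems in characteristic $p$. Section \ref{sec.Sard} isolates a class of morphisms for which it holds. The definition bounds a cone of covectors, as in Beilinson's theory of singular support \cite{Bei16}, and the general position argument goes back to Flenner \cite{Fle77}. Section \ref{sec.Varieties} runs de Jong's induction, using Temkin's stable modification theorem \cite{Tem10}, so as to produce alterations in this class. Section \ref{sec.Main} proves the Main Theorem and Section \ref{sec.Applications} gives the applications.

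\section{Sard morphisms and a Bertini theorem}\label{sec.Sard}

In this section $R_0$ is an excellent domain of characteristic $p$ and finite dimension, and $R$ is a finite $R_0$-algebra. Schemes are of finite type over $R_0$ unless stated otherwise. Unadorned products and differentials are over $\bF_p$.

\subsection{Dimensions and differentials}

For a point $y$ over $\fp\in\Spec R_0$, set
\[
\delta(y)=\dim R_0-\height\fp+\trdeg\big(\kappa(y)/\kappa(\fp)\big)\geq 0.
\]
If $y'$ is a specialization of $y$, then $\delta(y)-\delta(y')$ is the codimension of $y'$ in $\overline{\{y\}}$, by the dimension formula. For a subset $Q$, let $\delta(Q)$ be the supremum of $\delta$ on $Q$. We write $\Omega_Y(y)=\Omega_Y\otimes\kappa(y)$ and $\edim y=\dim_{\kappa(y)}\fm_y/\fm_y^2$. Since $\bF_p$ is perfect, the sequence
\begin{equation}\label{eq.Cotangent}
0\to\fm_y/\fm_y^2\to\Omega_Y(y)\to\Omega_{\kappa(y)}\to0
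\end{equation}
is exact. The space $\Omega_Y(y)$ may be infinite dimensional.

An \emph{snc pair} $(Y,E)$ is a regular scheme with a finite family $E=\{E_i\}$ of effective Cartier divisors such that, at each point, the equations of the $E_i$ through that point are part of a regular system of parameters. Its \emph{strata} are the regular schemes $\bigcap_{i\in\Lambda}E_i\setminus\bigcup_{i\notin\Lambda}E_i$, including the one for $\Lambda=\emptyset$.

\begin{lemma}\label{lem.Specialize}
Given finitely many constructible sets $Q_i\subseteq Y_i\times\bA^N$, there is a closed point $\lambda\in\bA^N_{\bF_p}$ whose fibers satisfy $\delta(Q_{i,\lambda})\leq\delta(Q_i)-N$ for all $i$.
\end{lemma}
\begin{proof}
Replace each $Q_i$ by its closure. Choose a closed point of the first factor $\bA^1$ that is not the image of a generic point of any $Q_i$. Passing to the fibers over this point lowers each $\delta(Q_i)$. Now repeat over its residue field.
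\end{proof}

\begin{lemma}\label{lem.Stratify}
Suppose $u_1,\dots,u_k$ are functions on an affine scheme $Y$. Then $Y$ has a finite partition into regular integral locally closed subschemes $Y_\alpha$, with functions $w_1,\dots,w_{n_\alpha}$ defined near each $Y_\alpha$, such that:
\begin{enumerate}[\rm(a)]
\item the $dw_j$ are linearly independent in $\Omega_Y(y)$ for every $y\in Y_\alpha$;
\item each $du_i$ is an $\cO_{Y_\alpha}$-linear combination of the $dw_j$ in $\Omega_Y\otimes\cO_{Y_\alpha}$;
\item $\edim y+\delta(y)$ is constant on $Y_\alpha$, and $n_\alpha\geq\edim y+\delta(y)-\min_{Y_\alpha}\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Noetherian induction, it suffices to treat a dense open subset $Y_\alpha$ of an integral closed subscheme $V(\fp)$. Shrink so that $Y_\alpha$ is regular and $\fp/\fp^2$ is free, with basis $w'$. Regularity of $Y_\alpha$ implies that $w'$ is independent in $\fm_y/\fm_y^2$, so $\edim y=|w'|+\delta(Y_\alpha)-\delta(y)$.

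Let $K$ be the function field of $Y_\alpha$. Choose a $p$-independent tuple $w''$ in $K$ whose differentials span a subspace of $\Omega_K$ containing the $du_i$. Regular systems of parameters are $p$-independent, so we may take $|w''|\geq\dim Y_\alpha$. After shrinking, $w''$ lifts to $Y$, and (b) and (c) hold for $w=(w',w'')$. The scheme $Y_\alpha[z]/(z_j^p-w''_j)$ is integral and excellent, so it is regular after shrinking again. By \eqref{eq.Cotangent} for $Y_\alpha[z]$, this says that $dw''$ is independent in every $\Omega_{Y_\alpha}(y)$. This gives (a).
\end{proof}

In particular, the set of $(y,\xi)\in Y\times\bA^k$ with $\sum\xi_i\,du_i=0$ in $\Omega_Y\otimes\kappa(y,\xi)$ is constructible. Together with Chevalley's theorem, this shows that all the sets to which we apply Lemma \ref{lem.Specialize} are constructible.

\subsection{Sard morphisms}

Suppose $Y\to V$ is a morphism and $v\in V$. Let
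\[
C_v(Y)\subseteq\Omega_V(v)\otimes\overline{\kappa(v)}
\]
be the set of covectors whose pullback to $Y$ vanishes at some $\overline{\kappa(v)}$-point over $v$. Locally on $V$, cover $Y$ by finitely many closed subschemes of affine spaces over $V$. Then $C_v(Y)$ lies in the span of the differentials of the coefficients of their equations. It is therefore a constructible cone in a finite dimensional space.

\begin{definition}
We say that $Y$ is \emph{Sard over $v$} if $\dim C_v(Y)\leq\edim v$. It is \emph{Sard over $V$} if this holds for all $v\in V$.
\end{definition}

\begin{lemma}\label{lem.SardProperties}
Suppose $Y\to V$ is a morphism.
\begin{enumerate}[\rm(a)]
\item If the fiber $Y_v$ is smooth over $\kappa(v)$, then $Y$ is Sard over $v$.
\item A scheme is Sard over $V$ if it is smooth over a scheme that is Sard over $V$, or if it is a finite union of subschemes that are Sard over $V$. If $Y\to V$ factors through a closed subscheme $V'$, then $Y$ is Sard over $V$ if and only if it is Sard over $V'$.
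\item The Sard property is preserved by flat base change to any excellent scheme, and by taking the product with a morphism of finite type $\bF_p$-schemes that has smooth fibers.
\item If $V\to V'$ is quasi-finite and $Y\to V'$ has smooth fibers, then so does $Y\to V$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), $\Omega_{\kappa(v)}\otimes\cO_{Y_v}\to\Omega_{Y_v}$ is locally split injective, so $C_v(Y)$ lies in the span of $\fm_v/\fm_v^2$. The first part of (b) is clear. For the second, the kernel of $\Omega_V(v)\to\Omega_{V'}(v)$ has dimension equal to the difference of the embedding dimensions.

Under base change, the new cone is the image of the old one, because the differentials of a fiber product form a pushout. Embedding dimension does not drop along a flat local map \cite{Lec64}. For a product, the cone is the product of the two cones, and the embedding dimension is at least the sum by \eqref{eq.Cotangent}. This proves (c). In (d), a geometric fiber over $V'$ is reduced, so it is a disjoint union of geometric fibers over $V$.
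\end{proof}

Suppose $f_1,\dots,f_N$ are sections of a line bundle on $V$. Using a local trivialization, let $\Lambda_v\subseteq\kappa(v)\oplus\Omega_V(v)$ be the span of the jets $(f_i(v),df_i)$. We call the system \emph{rich} if
\begin{enumerate}[(i)]
\item every $\Lambda_v$ surjects onto $\kappa(v)\oplus(\Omega_{V/R_0}\otimes\kappa(v))$, and
\item $V$ has a finite partition into constructible sets $V_\alpha$ on which
\[
\dim\Lambda_v\geq1+\edim v+\delta(v)-\min\nolimits_{V_\alpha}\delta.
\]
\end{enumerate}
By Lemma \ref{lem.Stratify}, some power of any ample line bundle has a rich system. The product of a rich system with a base point free system is rich.

\begin{lemma}\label{lem.Bertini}
Suppose $f_1,\dots,f_N$ is a rich system on $V$ and $f_0$ is another section of the same line bundle. Suppose $Y$ is regular and Sard over $V$, and $Q\subseteq V$ is constructible. Then there is a closed point $\lambda\in\bA^N_{\bF_p}$ such that $f_\lambda=f_0+\sum\lambda_if_i$ has the following properties.
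\begin{enumerate}[\rm(a)]
\item Its zero scheme $Y_\lambda\subseteq Y\otimes\bF_p(\lambda)$ is a regular divisor, possibly empty, and is Sard over $V$.
\item If $V$ is an $R$-scheme and $Y$ is Sard over $\Spec R$, then so is $Y_\lambda$.
\item $\delta(Q\cap V(f_\lambda))\leq\delta(Q)-1$.
\end{enumerate}
One $\lambda$ can be chosen to work for finitely many $Y$ at once.
\end{lemma}
\begin{proof}
We apply Lemma \ref{lem.Specialize} to finitely many sets. For (c), use $\{(v,\lambda):v\in Q,\ f_\lambda(v)=0\}$. For regularity, use the set of $(v,\lambda)\in V_\alpha\times\bA^N$ such that the jet of $f_\lambda$ at $v$ lies in $0\times C_v(Y)$. Its fiber over $v$ has dimension at most $N-\dim\Lambda_v+\edim v$, so it has $\delta\leq N-1+\min_{V_\alpha}\delta$. Its fiber over the chosen $\lambda$ is therefore empty. Thus $f_\lambda\notin\fm_y^2$ at every point $y$ of $Y_\lambda$.

Now let $V'$ be either $V$ or $\Spec R$, and assume $Y$ is Sard over $V'$. Apply Lemma \ref{lem.Stratify}, on an affine cover of $V'$, to the coefficients of local equations for $Y$ and for $f_0,\dots,f_N$. On each piece $V'_\beta$ we get independent differentials $dw_1,\dots,dw_n$ whose span contains $C_{v'}(Y_\lambda)$ for all $\lambda$ and all $v'\in V'_\beta$. Let $e$ be the constant value of $\edim v'+\delta(v')$. Consider the set $\Xi$ of triples $(v,\xi,\lambda)\in V\times\bA^n\times\bA^N$, with $v$ over a point $v'\in V'_\beta$, such that
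\[
f_\lambda(v)=0\quad\text{and}\quad df_\lambda-\textstyle\sum\xi_j\,dw_j\in C_v(Y).
\]
By \eqref{eq.Cotangent} and Cartier's equality \cite[Theorem 26.10]{Mat89}, the map $\Omega_{V'}(v')\otimes\kappa(v)\to\Omega_V(v)$ satisfies
\[
\dim\operatorname{coker}-\dim\ker=\edim v-\edim v'+\delta(v)-\delta(v')=\edim v+\delta(v)-e.
\]
By (i), $\Lambda_v$ and the $dw_j$ together span a space of dimension at least $1+n+\edim v+\delta(v)-e$. Hence the fiber of $\Xi$ over $v$ has dimension at most $N-1+e-\delta(v)$. We can thus arrange that $\delta(\Xi_\lambda)\leq e-1$. Then, for each $v'$, the vectors $\xi$ occurring in $\Xi_\lambda$ over $v'$ form a set of dimension at most $\edim v'-1$.

A covector vanishes at a point of $Y_\lambda$ exactly when it is a multiple of $df_\lambda$ on $Y$ there. So $C_{v'}(Y_\lambda)$ lies in the union of $C_{v'}(Y)$ and the cone over these $\xi$. It has dimension at most $\edim v'$.
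\end{proof}

\subsection{Multisections}

The next result lets us cut a vector bundle down to a finite cover of its base.

\begin{proposition}\label{prop.Cut}
Suppose $X$ is projective over $R$ and $L_1,\dots,L_M$ are ample. Let $T$ be the total space of $\bigoplus L_j$, with tautological sections $s_j$, and let $T^f\to T$ be finite and surjective. Suppose $(W,E)$ is an snc pair over $T^f$ whose strata are Sard over $T^f$. Then, after a finite extension of $\bF_p$, there are sections $f_j\in\Gamma(T^f,L_j^{\ell})$ for some $\ell$, with common zero scheme $T'$, such that:
\begin{enumerate}[\rm(a)]
\item $T'\to X$ is finite and surjective;
\item $W'=W\times_{T^f}T'$ has pure codimension $M$ in $W$, and $(W',E|_{W'})$ is an snc pair whose strata are Sard over $T'$;
\item if the strata of $W$ are Sard over $\Spec R$, then so are those of $W'$.
\end{enumerate}
In addition, either one of the following can be arranged.
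\begin{enumerate}[\rm(1)]
\item $T'$ misses a given constructible set $Q\subseteq T^f$ with $\delta(Q)<M$.
\item If $X=\Spec R$, $L_j=\cO_X$, and $I\subseteq R$ is an ideal with $I\cO_W=\cO_W$, then $p\mid\ell$ and $f_j\equiv s_j^{\ell}-s_j$ modulo $I$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $T^f=\Spec_X\cB$. Each $L_j$ is ample on $T^f$, so there is a rich system in some $\Gamma(X,L_j^{\ell_j}\otimes\cB)$. Choose a coherent $\cO_X$-submodule $\cB_0\subseteq\cB$ that contains $\cO_X$ and the $L_j^{-1}s_j$, generates $\cB$ over $\cO_T$, and is such that these systems lie in $\Gamma(X,L_j^{\ell_j}\otimes\cB_0)$. For some $k$, the product $\cB_0\cB_0$ lies locally in the span of the $s^a\cB_0$ with $|a|\leq k$. Choose $\ell>k$, divisible by $p$, with every $L_j^{\ell-\ell_j}$ globally generated. Then $\Gamma(X,L_j^\ell\otimes\cB_0)$ contains a rich system.

Suppose $f_j\in s_j^\ell+\Gamma(X,L_j^\ell\otimes\cB_0)$ for each $j$. By induction on $|a|$, the sheaf $\cB$ is locally generated over $\cO_X[f_1,\dots,f_M]$ by the $s^a\cB_0$ with all $a_j<\ell$. So $(f_j)$ is a finite map from $T^f$ to the total space of $\bigoplus L_j^\ell$. It is surjective because the fibers of $T^f\to X$ have dimension $M$. This proves (a).

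Choose $f_1,\dots,f_M$ of this form successively, applying Lemma \ref{lem.Bertini} to all the strata each time. This gives (b), (c) and (1). For (2), take $f_0=s_j^\ell-s_j$ and multiply the rich system by generators of $I$. It remains rich on the complement of $V(I)$, and $W$ maps into that open set.
\end{proof}

\section{Alterations of varieties with smooth fibers}\label{sec.Varieties}

In this section varieties are integral and projective over an algebraically closed field $k$. The boundary of an snc pair is the family of its irreducible components.

We use the following form of semistable reduction for curves.

\begin{theorem}[de Jong, Temkin]\label{thm.Stable}
Suppose $C\to P$ is a surjective morphism of varieties of relative dimension one, and $\Sigma\subsetneq C$ is a reduced closed subscheme with $C\setminus\Sigma$ smooth over $P$. Then there are
\begin{itemize}
\item an alteration $P'\to P$ with $P'$ normal,
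\item a projective semistable curve $C'\to P'$ with smooth generic fiber,
\item a divisor $D'\subseteq C'$, contained in the smooth locus and \'etale over $P'$, and
\item a $P'$-morphism $C'\to C\times_PP'$,
\end{itemize}
such that the preimage of $(C\setminus\Sigma)\times_PP'$ is dense and maps isomorphically onto it, and $D'$ is its complement on the generic fiber. If the generic fibers of $C$ and $\Sigma$ are smooth, then $P'\to P$ can be taken generically \'etale.
\end{theorem}

To deduce this from \cite[Theorems 1.2 and 1.5]{Tem10}, first extend $k(P)$ so that the normalized generic fiber is smooth and its marked points are separable. No extension is needed in the last case. Then normalize, flatten the curve and the marking \cite{RG71}, and take the stable modification. The latter exists after a generically \'etale alteration, and over a normal base it is an isomorphism over the semistable locus.

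\begin{proposition}\label{prop.deJong}
Suppose $V'\to V\to A$ are surjective morphisms of varieties, the first generically finite, and $D\subsetneq V$ is closed. Then there are an alteration $A_1\to A$ and a closed set $\Delta_1\subsetneq A_1$ with the following property. Let $(A_2,\Delta)$ be any snc pair that is an alteration of $A_1$, with $\Delta$ containing the preimage of $\Delta_1$. Then there are an snc pair $(Y,E)$, an alteration $Y\to V'$, and an $A$-morphism $Y\to A_2$ such that:
\begin{enumerate}[\rm(a)]
\item $E$ contains the preimages of $D$ and $\Delta$, and each stratum of $Y$ maps smoothly to a stratum of $A_2$;
\item each stratum of $Y$ has smooth fibers over the Stein factorization $Y^f$ of $Y\to V\times_AA_2$;
\item if $A=\Spec k$, then $Y\to V'$ is generically \'etale.
\end{enumerate}
\end{proposition}

The point is (b). The other assertions are due to de Jong \cite{dJ96,dJ97}, and we follow his induction.

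\begin{proof}
We induct on $n=\dim V-\dim A$. If $n=0$, take $A_1=V'$, let $\Delta_1$ be the preimage of $D$, and set $Y=A_2$. Suppose $n>0$.

\emph{Step 1: reductions.} We may alter $A$ and pass to dominant components of the base changes. We may also alter $V'$, and replace $V$ by a finite cover through which $V'$ factors. Components of $D$ that do not dominate $A$ can be absorbed into $\Delta_1$ at the end.

By flattening, we may assume that the fibers of $V\to A$ have dimension $n$ and those of $D\to A$ have smaller dimension. By \cite[Theorem 5.9]{dJ97}, after further alterations $V'\to A$ is a composition of semistable curves. Hence we may assume that $A$ and $V'$ are normal, that the fibers of $V'\to A$ have dimension $n$, and that the smooth locus is dense in each of them. Finally, replace $V$ by the Stein factorization of $V'\to V$, so that $V$ is normal and $V'\to V$ is birational.

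There is now a closed set $\Sigma\supseteq D$ in $V$, with fibers of dimension less than $n$ over $A$, outside of which $V'\to V$ is an isomorphism and $V\to A$ is smooth.

\emph{Step 2: fibering in curves.} Let $\sigma_1,\dots,\sigma_n$ be general forms of large degree on $V$, with common zero scheme $\beta$. Set $P=A\times\bP^{n-1}$. A closed point $(a,\lambda)\in P$ determines $n-1$ combinations of the $\sigma_i$, which cut out a subscheme $C_{a,\lambda}\subseteq V_a$. We claim that for \emph{every} $(a,\lambda)$ the following sets are finite:
\begin{itemize}
\item $\beta\cap V_a$;
\item $C_{a,\lambda}\cap\Sigma$;
\item the set of points of $C_{a,\lambda}\setminus\Sigma$ where the $n-1$ equations have dependent differentials on $V_a$.
\end{itemize}
Fix $(a,\lambda)$. In each case, requiring a given point to lie in the set imposes at least as many conditions on the $1$-jet of $\sigma$ as the dimension of the space in which the point moves. In large degree, the conditions at any $h$ distinct points are independent. So the pairs consisting of $\sigma$ and $h$ distinct points of the set form a family of dimension at most that of the space of all $\sigma$. Those $\sigma$ for which the set is infinite therefore have codimension at least $h$. Taking $h>\dim P$ proves the claim.

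Let $\wt V$ be the blowup of $V$ along $\beta$. The map $\wt V\to P$ has one-dimensional fibers. Let $\wt\Sigma$ be the union of the exceptional divisor, the preimage of $\Sigma$, and the non-smooth locus of $\wt V\to P$. By the claim, $\wt\Sigma$ is finite over $P$. The same count shows that a general hypersurface $\Sigma^+\subseteq\wt V$ of large degree containing $\wt\Sigma$ is finite over $P$.

If $A=\Spec k$, then Bertini's theorem on the normal variety $V$ shows that a general fiber of $\wt V\to P$ is smooth and transverse to $\wt\Sigma$. We may take $\Sigma^+$ transverse to it as well.

\emph{Step 3: construction of $Y$.} Let $C$ be the main component of $V'\times_V\wt V$. It is isomorphic to $\wt V$ outside $\Sigma^+$. Apply Theorem \ref{thm.Stable} to $C\to P$ and the preimage of $\Sigma^+$. Choose a closed set $D_P\subsetneq P$ outside of which $C'\to P'$ is smooth and $D'$ is the preimage of $\Sigma^+$. The inductive hypothesis for $P'\to P\to A$ and $D_P$ gives $A_1$ and $\Delta_1$. For each $(A_2,\Delta)$ it gives an snc pair $(Y',E')$ over $P'$, with Stein factorization $Y'^f$.

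Let $Y_1$ be a connected component of $C'\times_{P'}Y'$. Give it the boundary formed by the preimages of $D'$ and $E'$. At a node, $Y_1$ is \'etale locally defined by $uv=\prod t_i^{a_i}$, where the $t_i$ are equations for $E'$. Hence $Y_1$ is toroidal and its strata map smoothly to strata of $Y'$. Let $(Y,E)\to Y_1$ be a projective toroidal resolution with simple normal crossings boundary \cite{Niz06}. Under a subdivision of fans, orbits map smoothly onto orbits. So every stratum $S$ of $Y$ maps smoothly to a stratum $S'$ of $Y'$. This proves (a) and (c).

\emph{Step 4: proof of {\rm(b)}.} The preimages in $Y$ of $\Sigma^+$ and of $\beta$ are Cartier divisors supported in $E$. Thus each of them either contains $S$ or is disjoint from it. Over $V\setminus\beta$ the Stein factorization $Y^f$ maps to $Y'^f$. There are three cases, and each ends with Lemma \ref{lem.SardProperties}(d).

If $S$ lies over $\beta$, then it maps into a closed subscheme of $Y^f$ that is finite over $A_2$. The map $S\to A_2$ has smooth fibers by (a).

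If $S$ lies over $\Sigma^+$ but not over $\beta$, then it maps into a subscheme of $Y^f$ that is quasi-finite over $Y'^f$. The map $S\to S'\to Y'^f$ has smooth fibers by induction.

Otherwise $S$ is smooth over $(\wt V\setminus\Sigma^+)\times_PS'$, so it has smooth fibers over $(\wt V\setminus\Sigma^+)\times_PY'^f$. The part of $Y^f$ lying over $\wt V\setminus\Sigma^+$ is finite over this last scheme.
\end{proof}

\section{Regular alterations of excellent schemes}\label{sec.Main}

Let $R_0$ be as in Section \ref{sec.Sard}. Fix an integral projective $R_0$-scheme $X_0$ dominating $\Spec R_0$, and an effective Cartier divisor $D_0$ on $X_0$. We carry the Sard property through the induction.

\begin{definition}\label{def.Admissible}
A closed set $Z\subsetneq\Spec R_0$, with complement $U$, is \emph{admissible} if there are
\begin{itemize}
\item a finite $R_0$-algebra $R$,
\item a projective alteration $X\to X_0$ and an $R_0$-morphism $X\to\Spec R$, and
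\item divisors $D_1,\dots,D_r$ on $X_U$ whose union contains the preimage of $D_0$,
\end{itemize}
such that $(X_U,\{D_i\})$ is an snc pair whose strata are Sard over $\Spec R$.
\end{definition}

\begin{proposition}\label{prop.Step}
If $Z$ is admissible and $\eta$ is a generic point of $Z$, then there is an admissible set contained in $Z\setminus\{\eta\}$.
\end{proposition}

The proof occupies the next four subsections. Fix data as in Definition \ref{def.Admissible}. After blowing up their closures, we may assume that the $D_i$ are Cartier divisors on $X$. Let $I\subseteq R_0$ be the prime ideal $\eta$, and set
\[
R^{(n)}=R_\eta/I^nR_\eta,\qquad\widehat R=\varprojlim R^{(n)},\qquad X^{(n)}=X\otimes_RR^{(n)},\qquad d=\delta(X)-\delta(\eta).
\]
The ring $\widehat R$ is a finite product of complete local rings. A \emph{coefficient algebra} is a product of coefficient fields of its factors.

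Given a line bundle $H_0$ on $X$, set $H_i=H_0(D_i)$ for $1\le i\le r$. Let $\wt X\to X$ be the $\bG_m^{r+1}$-torsor that trivializes $H_0,\dots,H_r$. The canonical sections of the $\cO_X(D_i)$ become functions $x_1,\dots,x_r$ on $\wt X$. Locally on $X$, this construction does not depend on $H_0$.

\subsection{The Jacobian ideal}

\begin{lemma}\label{lem.Jacobian}
After extending $\bF_p$ to a finite field and passing to a component of $X$, there are a coefficient algebra $\kappa\subseteq\widehat R$, an integer $e$, and an ideal $J\subseteq\cO_X$ containing $I^{e-1}$, such that
\[
\Fitt_{d+1}\big(\Omega_{\wt X^{(n)}/\kappa[x_1,\dots,x_r]}\big)=J\cO_{\wt X^{(n)}}
\]
for all $n>e$ and every choice of $H_0$.
\end{lemma}
\begin{proof}
We work with each local factor of $\widehat R$, making the finitely many choices of constants simultaneously. So assume $\widehat R$ is local. Since $R$ is excellent, the strata of $X_U$ remain regular over the punctured spectrum of $\widehat R$.

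We use the $\Gamma$-construction \cite[Section 6]{HH94}, see also \cite{Mur21}. Fix a $p$-basis of a coefficient field. For a cofinite subset $\Gamma$ there is a faithfully flat, purely inseparable, $F$-finite local extension $R^\Gamma$ of $\widehat R$ with $R^\Gamma/I^n=R^{(n)}[\Gamma^{1/p^\infty}]$. If $\Gamma$ is small enough, any finitely many given regular $\widehat R$-schemes of finite type remain regular over $R^\Gamma$. Thus we may assume that $X^\Gamma=X\otimes_RR^\Gamma$ is an snc pair off the closed fiber. Its strata there are Sard over $\Spec R^\Gamma$ by Lemma \ref{lem.SardProperties}(c).

Let $b_1^0,\dots,b_\rho^0$ be the elements of the $p$-basis outside $\Gamma$. By \eqref{eq.Cotangent} and Kunz's formula \cite[Proposition 2.3]{Kun76}, every $v\in\Spec R^\Gamma$ satisfies
\[
\dim\Omega_{R^\Gamma}(v)=\edim v+\rho+\dim R^\Gamma/v.
\]
Choose $f_1,\dots,f_N\in I\widehat R$ whose differentials generate $\Omega_{R^\Gamma}$ on the punctured spectrum, and set $b_j=b_j^0+\sum_k\lambda_{jk}f_k$. Fix a stratum $S$ and a non-closed point $v$. For a fixed $\mu\in\bP^{\rho-1}$, the condition $\sum\mu_j\,db_j\in C_v(S)$ has codimension at least $\rho+\dim R^\Gamma/v$ in the space of $\lambda$. So the condition that this holds for some $\mu$ has codimension greater than $\dim R^\Gamma/v$. The proof of Lemma \ref{lem.Specialize}, with $\dim R^\Gamma/v$ in place of $\delta(v)$, gives constants $\lambda$ for which it never holds. The $db_j$ are then independent at every point of every stratum off the closed fiber. Let $\kappa$ be the coefficient field containing $\Gamma$ and the $b_j$.

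Off the closed fiber, the $db_j$ and $dx_i$ are now independent at every point of $\wt X^\Gamma$. Indeed, the $dx_i$ with $x_i=0$ span the conormal space of the stratum, and the other $dx_i$ are independent along the torus. By Kunz's formula, $\Omega_{\wt X^\Gamma}$ is locally free of rank at most $\rho+d+r+1$ there. Hence $\Fitt_{d+1}$ of $\Omega_{\wt X^\Gamma}/(db,dx)$ contains $I^{e-1}$ for some $e$.

Modulo $I^{n-1}$, this module is the pullback of $\Omega_{\wt X^{(n)}/\kappa[x]}$. By faithful flatness and Nakayama's lemma, the Fitting ideal in the statement contains $I^{e-1}$ when $n>e$, and its image modulo $I^{e-1}$ is independent of $n$. It is torus invariant, so it comes from an ideal on $X^{(n)}$. Let $J$ be the preimage of that ideal in $\cO_X$.
\end{proof}

From now on, $n=2e+5$. Fix an ample line bundle $H$ on $X$. Take $H_0$ to be a very ample power of $H$, high enough that $H_i$ and $H_i\otimes H^{-1}\otimes J$ are globally generated for $0\leq i\leq r$.

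\subsection{An algebraic model}\label{subsec.Model}

For an integer $N$, set $M=(r+1)(N+1)$ and
\[
\wt B=\bA^r\times(\bA^{N+1}\setminus0)^{r+1},\qquad B=\wt B/\bG_m^{r+1}.
\]
The coordinates are $x_i$ for $1\leq i\leq r$, of weight $\epsilon_i-\epsilon_0$, and $y_{i\alpha}$ for $0\leq i\leq r$ and $0\leq\alpha\leq N$, of weight $\epsilon_i$. Thus $B$ is a vector bundle over $(\bP^N)^{r+1}$. Let $\overline B$ be a projective closure. For any scheme over $B$, a tilde denotes the pullback of the torsor $\wt B$.

Sections $g_{i\alpha}$ that generate the $H_i$ on $X^{(n)}$ define, together with the $x_i$, a map $X^{(n)}\to B_\kappa$. We use $R^{(n)}$-multiples of global sections, and take enough of them that this map is a closed immersion.

The subschemes $X^{(1)}\subseteq X^{(n)}\subseteq B_\kappa$ descend to subschemes $\cX_1\subseteq\cX\subseteq B_K$, where $K\subseteq\kappa$ is a product of finitely generated subfields of the factors of $\kappa$. These factors are all finite over $\kappa(\eta)$. So, after enlarging $K$, all its factors have the same transcendence degree $m$. Choosing separating transcendence bases makes $K$ a finite \'etale algebra over
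\[
k_0=\bF_p(c_1,\dots,c_m),
\]
the function field of $\bP^m$. Adjoin the further coordinates $\theta g_{0\alpha}$, where $\theta$ runs through a $k_0$-basis of $K$. Then $\cX\to B_{k_0}$ is a closed immersion. By adjoining coordinates equal to zero, we can increase $N$ without changing $m$. We may therefore assume that
\begin{equation}\label{eq.LargeN}
N\geq\delta(X)\quad\text{and}\quad M>\delta(X)+m+d+r+1.
\end{equation}
Multiplying all the $g_{i\alpha}$ by one element of $R_0\setminus I$ does not change the map to $B$. So we may also assume that they lift to sections $g_{i\alpha}\in\Gamma(X,H_i)$.

Let $\Phi$ be a column of homogeneous polynomials over $k_0$ defining $\cX$. Let $\partial\Phi$ be its Jacobian matrix with respect to the $M$ variables $y$, and set $\nu=M-d-1$. Since $K$ is \'etale over $k_0$, the matrix $\partial\Phi$ pulls back to a presentation of $\Omega_{\wt X^{(n)}/\kappa[x]}$. By Lemma \ref{lem.Jacobian}, its $\nu\times\nu$ minors generate $J$ on $\wt X^{(n)}$. Define ideals on $B_{k_0}$ by
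\begin{align*}
\fri&=\text{the ideal of }\cX_1,\\
\fj&=\fri^e+(\nu\times\nu\text{ minors of }\partial\Phi),\\
\fa&=\fj^2\fri^3+(\nu\times\nu\text{ minors of }(\partial\Phi\mid\Phi)\text{ involving the last column}).
\end{align*}
Extend them to ideals on $\bP^m\times\overline B$ cosupported in the closure $\cZ$ of $\cX$. Note that $\dim\cZ\leq m+d$. Let $V$ be the blowup of $\bP^m\times\overline B$ along $\fri\fj\fa$.

We apply Proposition \ref{prop.deJong} twice over $\overline{\bF}_p$. First apply it to $V=V\to\bP^m$, where $D$ is the union of the preimages of $\cZ$, of the divisors $x_i=0$, and of $\overline B\setminus B$. This gives $A_1$ and $\Delta_1$. Choose a power $q$ of $p$ such that the compositum of the function field of $A_1$ with $k_0^{1/q}$ is separable over $k_0^{1/q}$. Let $\bP^m_q\to\bP^m$ be the $q$th power map, so that $\bP^m_q$ has function field $k_0^{1/q}$. Now apply the proposition, over a point, to a model of this compositum that dominates $A_1$ and maps to $\bP^m_q$. Use the result as $A_2$ in the first application.

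Descending to a finite field, we obtain projective snc pairs $(A,\Delta)$ and $(Y,E)$ over $\bF_p$ with the following properties.
\begin{enumerate}
\item[(A)] There is a generically \'etale alteration $A\to\bP^m_q$. The strata of $A$ have smooth fibers over its Stein factorization.
\item[(Y)] There is a map $Y\to V_A:=V\times_{\bP^m}A$ such that $Y\to A\times\overline B$ is an alteration. The boundary $E$ contains the preimages of $D$ and $\Delta$. Each stratum of $Y$ is smooth over a stratum of $A$, and has smooth fibers over the Stein factorization $Y^f$ of $Y\to V_A$.
\end{enumerate}

\subsection{Mapping to the parameter space}

We next construct a morphism to $A$ that is transverse to $\Delta$ away from $Z$. On $X^{(n)}$, the construction only extends the coefficient algebra.

\begin{lemma}\label{lem.Parameters}
There are a finite $R$-algebra $R'$ and an integral closed subscheme $X'\subseteq(X\otimes_RR')\times A$ that is an alteration of $X$, such that the projection $\gamma:X'\to A$ has the following properties.
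\begin{enumerate}[\rm(a)]
\item The pullbacks of the $D_i$ and of the components of $\Delta$ make $X'_U$ an snc pair whose strata are Sard over $\Spec R'$.
\item $R'^{(n)}=R^{(n)}\otimes_\kappa\kappa'$ for a finite reduced $\kappa$-algebra $\kappa'$. The restriction of $\gamma$ to $X'^{(n)}$ is induced by a $k_0$-homomorphism from the function field of $A$ to $\kappa'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose finitely many $b'_j\in\kappa$, $p$-independent in each factor, such that $\kappa_q=\kappa[b_j'^{1/q}]$ contains every $c_k^{1/q}$. Choose $b_j\in R$ whose image in $R^{(n)}$ is $b'_j$ times the $q$th power of an element of $R_0\setminus I$. Then
\[
R^{(n)}[z]/(z_j^q-b_j)=R^{(n)}\otimes_\kappa\kappa_q.
\]
Choose $a_0\in R_0\setminus I$ and $a_1,\dots,a_m\in R[z]$ with $a_k=a_0c_k^{1/q}$ in this ring. Let $t_1,\dots,t_h$ generate $I^n$, and introduce variables $s=(s_{jl},s'_{kl})$. Define
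\[
T_0=\Spec R[s,z]\big/\big(z_j^q-b_j-\textstyle\sum_ls_{jl}t_l\big),
\]
and map $T_0$ to $\bA^{m+1}$ by the functions $a_k+\sum_ls'_{kl}t_l$ for $0\le k\le m$. The scheme $T_0$ is finite and flat over $\Spec R[s]$. Wherever some $t_l$ is a unit we can solve for the $s_{jl}$ and $s'_{kl}$. Thus $T_0\to\Spec R\times\bA^{m+1}$ is smooth over $U$.

View $\bA^{m+1}$ as the cone over $\bP^m_q$. Let $A^+\to A$ be the pullback of the tautological line bundle, with boundary consisting of the preimage of $\Delta$ and the zero section. Then $A^+\to\bA^{m+1}$ is an alteration. By (A), its strata have smooth fibers over its Stein factorization $A^{+f}$. Set
\[
T^f=T_0\times_{\bA^{m+1}}A^{+f},\qquad W=X\times_RT_0\times_{\bA^{m+1}}A^+.
\]
Over $U$, the map $W\to T^f$ is a smooth base change of $X\times A^+\to\Spec R\times A^{+f}$. So $W_U$ is an snc pair, and its strata are Sard over $T^f$ by Lemma \ref{lem.SardProperties}(c).

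Apply Proposition \ref{prop.Cut}(2) to $W_U$ and $T^f\to\Spec R[s]$. We get $T'=\Spec R'$, finite and surjective over $\Spec R$. The scheme $W\times_{T^f}T'$ is closed in $(X\otimes_RR')\times A$ and surjects onto $X$. Over $U$, each of its components has $\delta=\delta(X)$. Let $X'$ be the closure of one that dominates $X$. Then $X'$ is an alteration of $X$, and (a) holds; by Lemma \ref{lem.SardProperties}(b) we may drop the zero section from the boundary.

After tensoring with $R^{(n)}$, the scheme $T_0$ becomes an affine space over $R^{(n)}\otimes_\kappa\kappa_q$. It maps to the generic point of $\bP^m_q$ through $k_0^{1/q}\to\kappa_q$. By (A), $T^f$ is \'etale over it. Our equations are congruent modulo the nilpotent ideal $I$ to the polynomials $s^\ell-s$, which have derivative $-1$. Hence $R'^{(n)}$ is finite \'etale over $R^{(n)}\otimes_\kappa\kappa_q$, and so it equals $R^{(n)}\otimes_\kappa\kappa'$ with $\kappa'$ finite \'etale over $\kappa_q$. The function field of $A$ is separable over $k_0^{1/q}$, so it maps into $\kappa'$ by Hensel's lemma. This proves (b).
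\end{proof}

\subsection{Perturbing the embedding}

Let $X''$ be the blowup of $X'$ along $JI\cO_{X'}$. It agrees with $X'$ over $U$. Choose a very ample $\cO_A(1)$ and a nonzero section of it. On $X''$, twist every $H_i$ by $\gamma^*\cO_A(1)$ and multiply every $g_{i\alpha}$ by this section, keeping the same notation. The section is nowhere zero over $\eta$, so the map to $B$ is unchanged there. By our choice of $H_0$, the line bundles
\[
L_i=H_i\otimes JI^3\cO_{X''}\subseteq H_i
\]
are ample: each is the pullback of the ample bundle $H\otimes\gamma^*\cO_A(1)$ on $X'$, tensored with a globally generated bundle that is ample over $X'$.

Let $T$ be the total space of $\bigoplus_iL_i^{\oplus N+1}$, a vector bundle of rank $M$ over $X''$. Adding the tautological sections to the $g_{i\alpha}$ gives sections $y_{i\alpha}$ of $H_i$ on $T$. Locally we have
\[
y=g+\tau s,
\]
where $\tau$ generates $JI^3\cO_{X''}$ and $s=(s_1,\dots,s_M)$ are fiber coordinates. Together with $\gamma$ and the $x_i$, these sections define a rational map
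\[
\varphi:T\dashrightarrow A\times B.
\]

Let $Q\subseteq T_U$ be the closed set where $\varphi$ is undefined or lands in the preimage of $\cZ$. Over $U$ we have $L_i=H_i$, so the $y$ are themselves fiber coordinates. The fibers of $Q$ over $X''$ thus have dimension at most $\max(M-N-1,\ m+d+r+1)$. By \eqref{eq.LargeN},
\begin{equation}\label{eq.SmallQ}
\delta(Q)<M.
\end{equation}
Set $W_0=(T_U\setminus Q)\times_{V_A}Y$, and write $E$ also for the pullback of the boundary of $Y$.

\begin{lemma}\label{lem.Away}
The pair $(W_0,E)$ is snc, its strata are Sard over $\Spec R'$, and each of its components has $\delta=\delta(T)$.
\end{lemma}
\begin{proof}
Work locally on $X'_U$ and trivialize the $H_i$. Then $W_0$ is open in $X'\times_{A\times\bA^r}\wt Y$. It is locally cut out of the regular scheme $X'\times\wt Y$ by $\dim A+r$ equations.

Let $S$ be a stratum of $Y$ of codimension $k$. By (Y), $\wt S$ maps smoothly to a stratum $S_A$ of $A$, and it maps into a single torus orbit $O\subseteq\bA^r$. The torus $\bG_m^{r+1}$ acts on $\wt S$ over $S_A$, and $O$ is a split quotient of this torus. So $\wt S\to S_A\times O$ is smooth. The preimage of $S_A\times O$ in $X'$ is a stratum $S_X$ of the pair in Lemma \ref{lem.Parameters}(a), and it has the same codimension as $S_A\times O$.

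It follows that the preimage of $S$ in $W_0$ is smooth over $S_X$. In particular it is regular, of codimension $\dim A+r+k$ in $X'\times\wt Y$. Hence the equations of $W_0$, together with the $k$ equations of $S$, are part of a regular system of parameters. The assertions follow, using Lemma \ref{lem.SardProperties}(b).
\end{proof}

The scheme $W_0$ surjects onto $T_U\setminus Q$. Let $W\subseteq T\times Y$ be the closure of a component that dominates $T$. It is an alteration of $T$. The next lemma is the reason for our choice of the ideal $\fa$.

\begin{lemma}\label{lem.Near}
In a neighborhood of the fiber of $T$ over $\eta$, the map $\varphi$ lifts to a morphism to $V_A$, and $Q$ is empty. At each point $w\in W$ over $\eta$:
\begin{enumerate}[\rm(a)]
\item $W$ is open in $T\times_{V_A}Y$, and $(W,E)$ is snc;
\item the stratum through $w$ has smooth fiber over $\Spec R'$.
\end{enumerate}
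\end{lemma}
\begin{proof}
We pass to the torsors and compute in a local ring of $\wt T$ at a point over $\eta$. This ring is a domain, and by Lemma \ref{lem.Parameters}(b) it contains $k_0$ via $\gamma$. For a polynomial $f\in k_0[x,y]$, write $f(y)$ and $f(g)$ for its two evaluations. Then
\begin{equation}\label{eq.Close}
f(y)\equiv f(g)\pmod{JI^3}.
\end{equation}
Modulo $I^n$, the element $f(g)$ is pulled back from $\wt X^{(n)}$. In particular $\Phi(g)\equiv0$ modulo $I^n$, and $I^n\subseteq J^2I^5$.

\emph{The ideals become invertible.} By \eqref{eq.Close} and Nakayama's lemma, $\fri$ pulls back to $I$. This shows that $Q$ is empty nearby. In the same way, the $\nu\times\nu$ minors of $\partial\Phi(y)$ generate $J$, and $\fj$ pulls back to $J$. Taylor's formula gives
\begin{equation}\label{eq.Taylor}
\Phi(y)\equiv\tau\,\partial\Phi(y)\,s\pmod{J^2I^5}.
\end{equation}
So the minors of $(\partial\Phi\mid\Phi)$ involving the last column lie in $\tau J=J^2I^3$, and $\fa$ pulls back to $J^2I^3$. All three pullbacks are invertible, so $\varphi$ lifts to $V_A$.

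Choose $t\in\fri$ and a $\nu\times\nu$ minor $j$ of $\partial\Phi$ that generate $I$ and $J$ in our local ring. On $\wt V$ the ideals $\fri$, $\fj$ and $\fa$ are invertible. An element of such an ideal generates it as soon as it generates its nonzero pullback under a local map to a domain. Hence $t$, $j$ and $j^2t^3$ generate $\fri$, $\fj$ and $\fa$ at the image point of $\wt V$.

\emph{Linear relations among the $s_i$.} Take $\tau=j(g)t(g)^3$. By \eqref{eq.Close}, $\tau/jt^3\equiv1$ modulo $I^2$. Renumber so that $j$ uses the first $\nu$ columns. Apply Cramer's rule to the corresponding $\nu$ rows of \eqref{eq.Taylor}, and divide by $j^2t^3$. We get
\begin{equation}\label{eq.Linear}
s_i+\sum_{k>\nu}\alpha_{ik}s_k-\beta_i\equiv0\pmod{I^2}\qquad(1\leq i\leq\nu).
\end{equation}
Here $\alpha_{ik}\in\fj/j$ and $\beta_i\in\fa/j^2t^3$ are functions on $\wt V$.

\emph{Counting generators.} Let $\wt w\in\wt W$ lie over $w$, and let $\cO$ be the local ring of $\wt T\times_{\wt V_A}\wt Y$ at $\wt w$. Replace $\kappa'$ by the relevant field factor. Modulo $I^2$, the local ring of $\wt X''$ is a localization of the $\kappa'$-algebra generated by the $x_i$, the $g_{i\alpha}$, and the ratios
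\[
t'(g)/t(g)\quad(t'\in\fri),\qquad j'(g)/j(g)\quad(j'\in\fj).
\]
By \eqref{eq.Close}, each of these is congruent modulo $I^2$ to the corresponding function on $\wt V$. So $\cO/I^2\cO$ is a quotient of a local ring of $\wt Y_{\kappa'}\times\bA^M$, where $\wt Y_{\kappa'}=\wt Y\times_A\Spec\kappa'$. Using \eqref{eq.Linear} to eliminate $s_1,\dots,s_\nu$, we obtain a surjection
\[
\mathcal P\to\cO/I^2\cO
\]
from a local ring $\mathcal P$ of $\wt Y_{\kappa'}\times\bA^{d+1}$.

By (Y), $\wt Y_{\kappa'}$ is an snc pair of dimension $r+M$ whose strata are smooth over $\kappa'$. Thus $\mathcal P$ is regular, of dimension
\[
r+M+d+1-\trdeg\big(\kappa(\wt w)/\kappa'\big)=\delta(\wt W)-\delta(\wt w)=\dim\cO_{\wt W,\wt w}.
\]
Since $I^2\cO$ lies in the square of the maximal ideal, and $\cO$ surjects onto $\cO_{\wt W,\wt w}$, we have
\[
\edim\cO\leq\dim\mathcal P=\dim\cO_{\wt W,\wt w}\leq\dim\cO.
\]
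Therefore $\cO=\cO_{\wt W,\wt w}$ is regular, and it has the same cotangent space as $\mathcal P$. The equations $e_1,\dots,e_k$ of the components of $E$ through $\wt w$ are part of a regular system of parameters of $\mathcal P$, hence of $\cO$. This proves (a).

Finally, $E$ contains the preimage of $\cZ$, so $t$ is a unit times a nonconstant monomial in the $e_i$. Hence $\cO/(e_1,\dots,e_k)$ is a quotient of $\mathcal P/(e_1,\dots,e_k)$. These are regular local rings of the same dimension, so they are equal. The second is essentially smooth over $\kappa'$, which is the residue field of $R'$ at the image of $w$. This proves (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.Step}]
Each conclusion of Lemma \ref{lem.Near} is a constructible condition on the points of $T$ or of $W$. By Chevalley's theorem, they all hold over $Z\setminus Z'$ for some closed set $Z'\subseteq Z\setminus\{\eta\}$. Set $U'=\Spec R_0\setminus Z'$. Let $T^\circ=T_{U'}\setminus Q$, which is open in $T$, and let $W^\circ$ be its preimage in $W$.

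By Lemmas \ref{lem.Away}, \ref{lem.Near} and \ref{lem.SardProperties}(a), $(W^\circ,E)$ is an snc pair whose strata are Sard over $\Spec R'$. Its boundary contains the preimages of the $D_i$ and of $Z$, and hence that of $D_0$. Moreover, $W^\circ$ is open in $T^\circ\times_{V_A}Y$. By (Y), its strata have smooth fibers over $T^\circ\times_{V_A}Y^f$.

Let $T^f$ be the Stein factorization of $W\to T$. Over $T^\circ$ it is finite over $T^\circ\times_{V_A}Y^f$. By Lemma \ref{lem.SardProperties}(d) and (a), the strata of $W^\circ$ are Sard over $T^f$.

Apply Proposition \ref{prop.Cut}(1) to $W^\circ\to T^f\to T\to X''$ and the preimage of $Q$, using \eqref{eq.SmallQ}. We get $T'$, finite and surjective over $X''$ and missing $Q$. The scheme $W\times_{T^f}T'$ is projective and surjective over $X''$. Over $U'$ it is an snc pair, its strata are Sard over $\Spec R'$, and its components have $\delta=\delta(T)-M=\delta(X'')$. The closure of a component that dominates $X''$ is therefore a projective alteration of $X_0$. It shows that $Z'$ is admissible.
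\end{proof}

\subsection{The main result}

\begin{theorem}\label{thm.Main}
Suppose $R$ is a quasi-excellent $\bF_p$-algebra of finite Krull dimension, $X$ is an integral separated $R$-scheme of finite type, and $Z\subsetneq X$ is closed. Then there are an alteration $\pi:Y\to X$ and an open immersion of $Y$ into a regular integral projective $R$-scheme $\overline Y$ such that $\pi^{-1}(Z)\cup(\overline Y\setminus Y)$ is a simple normal crossings divisor.
\end{theorem}
\begin{proof}
By Chow's lemma we may assume that $X$ is quasi-projective. Taking a projective closure and adding the boundary to $Z$, we may assume that it is projective. Blow up $Z$ and normalize. This gives $X_0$ with a Cartier divisor $D_0$ supported on the preimage of $Z$.

Let $R_0$ be the normalization of the image of $R$ in $\Gamma(X,\cO_X)$. It is finite over $R$, and $X_0$ is projective and dominant over it. The completed local rings of $R_0$ are normal domains. Hence $R_0$ is universally catenary \cite[Theorem 31.6]{Mat89}, and so it is excellent.

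Let $K$ be the fraction field of $R_0$. Apply \cite[Theorem 4.1]{dJ96} to a component of $X_0\otimes\overline K$ and the preimage of $D_0$. The resulting projective snc pair has smooth strata and descends to a finite extension of $K$. Spread it out over a finite $R_0$-algebra and take its projective closure over $X_0$. Over a dense open subset of $\Spec R_0$, the finite algebra is regular and we have an snc pair whose strata are smooth over it. Thus an admissible set exists.

By Proposition \ref{prop.Step} and Noetherian induction, the empty set is admissible. We obtain a regular projective alteration of $X_0$ with a simple normal crossings divisor containing the preimage of $D_0$. That preimage is the support of a Cartier divisor, so it is a union of components.
\end{proof}

\begin{remark}\label{rem.Mixed}
The proof of Lemma \ref{lem.Parameters} uses that every finite extension of $k_0$ becomes separable over the rational function field $k_0^{1/q}$. We do not have a substitute for this step in mixed characteristic. We also make no claim about the degree or the separability of $\pi$.
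\end{remark}

\section{Applications}\label{sec.Applications}

\begin{corollary}\label{cor.Hypercover}
Suppose $R$ is a quasi-excellent ring of finite dimension containing a field. Then every integral separated $R$-scheme of finite type has a regular alteration, and every separated $R$-scheme of finite type has a proper hypercover by regular schemes.
\end{corollary}
\begin{proof}
The first assertion is Theorem \ref{thm.Main} in characteristic $p$ and \cite{Tem08} in characteristic zero. Applying it to the irreducible components, every separated $R$-scheme of finite type receives a proper surjection from a regular scheme. The hypercover is then built one degree at a time by covering the coskeleton, as in \cite[Section 6.2]{Del74}.
\end{proof}

\begin{corollary}\label{cor.TestIdeal}
Suppose $R$ is an $F$-finite normal domain and $\Delta$ is an effective $\bQ$-divisor with $K_R+\Delta$ $\bQ$-Cartier. Then there is a regular alteration $\pi:Y\to\Spec R$ such that
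\[
\tau(R,\Delta)=\operatorname{Tr}_\pi\,\Gamma\big(Y,\cO_Y(\lceil K_Y-\pi^*(K_R+\Delta)\rceil)\big).
\]
\end{corollary}
\begin{proof}
By \cite{BST15}, there is a finite cover of $\Spec R$ such that the formula holds for every normal alteration dominating it. An $F$-finite ring is excellent and of finite dimension \cite{Kun76}, so Theorem \ref{thm.Main} applies to this cover.
\end{proof}

\begin{remark}\label{rem.BS}
Suppose $R$ is a domain as in Corollary \ref{cor.Hypercover}, and $Y\to\Spec R$ is a regular alteration. Choose $c\neq0$ such that multiplication by $c$ on $R$ factors through $R\to\mathbb R\Gamma(Y,\cO_Y)$. It is shown at the start of \cite[Section 5]{MMGS} that
\[
c\,\overline{J^{n+k-1}}\subseteq J^k
\]
for every $n$-generated ideal $J$ and every $k\geq1$. So, for rings containing a field, the annihilator needed for the uniform Artin-Rees and uniform Brian\c{c}on-Skoda theorems always comes from a single regular alteration.
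\end{remark}

\begin{thebibliography}{MMGS25}

\bibitem[Bei16]{Bei16} A.~Beilinson, \emph{Constructible sheaves are holonomic}, Selecta Math. (N.S.) \textbf{22} (2016), 1797--1819.

\bibitem[BST15]{BST15} M.~Blickle, K.~Schwede, and K.~Tucker, \emph{$F$-singularities via alterations}, Amer. J. Math. \textbf{137} (2015), 61--109.

\bibitem[CP19]{CP19} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra \textbf{529} (2019), 268--535.

\bibitem[dJ96]{dJ96} A.~J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{83} (1996), 51--93.

\bibitem[dJ97]{dJ97} A.~J. de Jong, \emph{Families of curves and alterations}, Ann. Inst. Fourier (Grenoble) \textbf{47} (1997), 599--621.

\bibitem[Del74]{Del74} P.~Deligne, \emph{Th\'eorie de Hodge. III}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{44} (1974), 5--77.

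\bibitem[Elk73]{Elk73} R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{6} (1973), 553--603.

\bibitem[Fle77]{Fle77} H.~Flenner, \emph{Die S\"atze von Bertini f\"ur lokale Ringe}, Math. Ann. \textbf{229} (1977), 97--111.

\bibitem[Hir64]{Hir64} H.~Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero. I, II}, Ann. of Math. (2) \textbf{79} (1964), 109--326.

\bibitem[HH94]{HH94} M.~Hochster and C.~Huneke, \emph{$F$-regularity, test elements, and smooth base change}, Trans. Amer. Math. Soc. \textbf{346} (1994), 1--62.

\bibitem[Hun92]{Hun92} C.~Huneke, \emph{Uniform bounds in Noetherian rings}, Invent. Math. \textbf{107} (1992), 203--223.

\bibitem[ILO14]{ILO14} L.~Illusie, Y.~Laszlo, and F.~Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque \textbf{363--364} (2014).

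\bibitem[Kun76]{Kun76} E.~Kunz, \emph{On Noetherian rings of characteristic $p$}, Amer. J. Math. \textbf{98} (1976), 999--1013.

\bibitem[Lec64]{Lec64} C.~Lech, \emph{Inequalities related to certain couples of local rings}, Acta Math. \textbf{112} (1964), 69--89.

\bibitem[MMGS25]{MMGS} L.~Ma, P.~M. McDonald, R.~R.G., and K.~Schwede, \emph{The Brian\c{c}on-Skoda theorem for pseudo-rational and Du Bois singularities and uniformity in excellent rings}, arXiv:2510.11540.

\bibitem[Mat89]{Mat89} H.~Matsumura, \emph{Commutative ring theory}, second ed., Cambridge University Press, 1989.

\bibitem[Mur21]{Mur21} T.~Murayama, \emph{The gamma construction and asymptotic invariants of line bundles over arbitrary fields}, Nagoya Math. J. \textbf{242} (2021), 165--207.

\bibitem[Niz06]{Niz06} W.~Nizio{\l}, \emph{Toric singularities: log-blow-ups and global resolutions}, J. Algebraic Geom. \textbf{15} (2006), 1--29.

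\bibitem[RG71]{RG71} M.~Raynaud and L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971), 1--89.

\bibitem[Tem08]{Tem08} M.~Temkin, \emph{Desingularization of quasi-excellent schemes in characteristic zero}, Adv. Math. \textbf{219} (2008), 488--522.

\bibitem[Tem10]{Tem10} M.~Temkin, \emph{Stable modification of relative curves}, J. Algebraic Geom. \textbf{19} (2010), 603--677.

\bibitem[Tem17]{Tem17} M.~Temkin, \emph{Tame distillation and desingularization by $p$-alterations}, Ann. of Math. (2) \textbf{186} (2017), 97--126.

\end{thebibliography}

\end{document}
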